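\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem*{corone}{Corollary 1}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{Rank Rigidity in Negative Curvature without Pinching or Extremality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study closed, negatively curved $n$-manifolds in which every geodesic carries a parallel field making curvature $-a^2$ with it. The value $-a^2$ need not be extremal, and no pinching is assumed. We prove that such a manifold is locally symmetric if $n=4$, or if $n\equiv 2 \pmod 4$ and $-a^2$ is a regular value of the sectional curvature at one point. In all but $35$ dimensions we prove local symmetry whenever every geodesic carries $\rho(n)$ independent such fields, where $\rho(n)\le 2\log_2 n+2$ is the Radon--Hurwitz number. For odd $n$ we have $\rho(n)=1$, and this is a theorem of Constantine. The proofs use Brin's transitivity group, but the second Bianchi identity takes the place of ergodicity of the frame flow.
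\end{abstract}

\section{Introduction}

A rank rigidity theorem recognizes a symmetric space from the curvature of parallel fields along its geodesics. Ballmann \cite{Ballmann} and Burns--Spatzier \cite{BS} proved such a theorem for the curvature value $0$ in nonpositive curvature. Hamenst\"adt \cite{Ham} treated the value $-1$ when $K\le -1$, and Connell, Nguyen and Spatzier \cite{CNS} treated the value $-1$ when $-1\le K\le -1/4$. In these results the value is extremal, so that the parallel fields are eigenvectors of the Jacobi operator and can be rescaled to Jacobi fields.

Constantine \cite{Con} found that extremality can sometimes be dropped. Fix $a>0$, and call a parallel unit normal field along a geodesic \emph{distinguished} if the plane it spans with the velocity has curvature $-a^2$ at all times. He proved that a closed, negatively curved manifold with a distinguished field along every geodesic has constant curvature, provided that its dimension is odd or its curvature is strictly $(.93)^2$-pinched. The pinching serves to make the $2$-frame flow ergodic. The constant has therefore been lowered by the work of Ceki\'c, Lefeuvre, Moroianu and Semmelmann \cite{CLMS}, and a recent preprint of Zhang and Zhang \cite{ZZ} brings it down to $1/4$.

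At that point the method stops, and the conclusion must change. Complex hyperbolic space, with $-4\le K\le -1$, has distinguished fields along every geodesic for each $a\in[1,2]$. For $1<a<2$ these fields span the normal space, and none of them is an eigenvector of the Jacobi operator. The conclusion to aim for is thus local symmetry. We obtain it here with no pinching at all.

Write $n=2^{4b+c}m$ with $m$ odd and $0\le c\le 3$, and let $\rho(n)=8b+2^c$. Call $n$ \emph{admissible} if $4\nmid n$ or if $n>\rho(n)(3\rho(n)-2)$.

\begin{thmone}
Let $M$ be a closed, negatively curved manifold of admissible dimension $n$. If every geodesic carries $\rho(n)$ linearly independent distinguished fields, then $M$ is locally symmetric.
\end{thmone}

Linear combinations of the fields are not assumed to be distinguished. For odd $n$ the theorem asks for one field and is Constantine's. For $n\equiv2\pmod 4$ it asks for two. Apart from $4$ and $8$, where the hypothesis cannot hold, there are $35$ inadmissible dimensions, the largest being $1024$.

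In half of the even dimensions, one field is enough for all but finitely many values of $a$.

\begin{corone}
Let $M$ be a closed, negatively curved manifold of dimension $n\equiv 2\pmod 4$, $n\ge6$, with a distinguished field along every geodesic. If at some point $x$ the number $-a^2$ is a regular value of the sectional curvature on the Grassmannian of planes in $T_xM$, then $M$ is complex hyperbolic.
\end{corone}

In dimension four the pinching condition can be deleted with nothing put in its place.

\begin{thmtwo}
A closed, negatively curved $4$-manifold with a distinguished field along every geodesic is real or complex hyperbolic.
\end{thmtwo}

To our knowledge these are the first results for non-extremal values in even dimension that need no pinching. They fall short of the natural conjecture, that one field suffices in every dimension. Section \ref{sec:conclusion} describes the case that remains.

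Section \ref{sec:background} collects what we need about the frame flow. In Section \ref{sec:trans} we show that Brin's transitivity group is transitive on the unit sphere of a subspace of codimension less than $\rho(n)$. Under the hypothesis of Theorem 1 this gives a large flow-invariant bundle $E$ on which the curvature $K(v,\cdot)$ is constant. The main work is in Section \ref{sec:bianchi}. There the second Bianchi identity shows that $E$ consists of eigenvectors of the Jacobi operator, and then that the curvature tensor is parallel. Theorem 2 is proved in Section \ref{sec:four}.

\section{Notation and background}\label{sec:background}

Throughout, $M$ is smooth, closed, connected and negatively curved, of dimension $n\ge3$. Its unit tangent bundle is $T^1M$, with fibers $S_x$. We put $R(x,y)=[\nabla_x,\nabla_y]-\nabla_{[x,y]}$ and $R(x,y,z,w)=\ip{R(x,y)z}{w}$. The Jacobi operator is $R_v=R(\cdot,v)v$, and the same notation is used for other curvature tensors. The tensor of constant curvature $1$ is $R^1$.

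Tensor bundles of $M$ are pulled back to $T^1M$, and $N$ is the bundle with fiber $N(v)=v^\perp$. A prime denotes covariant differentiation along the geodesic flow. A section $u$ is \emph{invariant} if $u'=0$, and \emph{even} or \emph{odd} if $u(-v)=\pm u(v)$. A geodesic is \emph{dense} if its velocity vectors are dense in $T^1M$. Almost every geodesic is dense. We regard a frame with first vector $v$ as an isometry $q:\R^{n-1}\to N(v)$.

\begin{thm}[Brin \cite{Brin75,Brin82}; see {\cite[Section 3]{CLMS}}]
After passing to a finite cover, $M$ is oriented and there are a closed connected subgroup $H\subset SO(n-1)$ and a principal $H$-subbundle $Q\to T^1M$ of the frame bundle, invariant under the frame flow, on which that flow is ergodic and has a dense orbit. Each $H$-invariant tensor on $\R^{n-1}$ defines a smooth invariant section over $T^1M$.
\end{thm}

The group $H$ is the \emph{transitivity group}. Our hypotheses lift to finite covers and our conclusions are local, so we work on this cover.

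\begin{thm}[Guillarmou--Paternain--Salo--Uhlmann {\cite[Theorem 4.1]{GPSU}}]
A smooth invariant section of a tensor bundle is \emph{polynomial}: its restrictions to the spheres $S_x$ are polynomials of uniformly bounded degree.
\end{thm}

\begin{thm}[Adams \cite{Adams}]
The sphere $S^{n-1}$ does not admit $\rho(n)$ pointwise independent vector fields.
\end{thm}

\begin{lemma}\label{lem:dense}
A frame in $Q$ over a dense geodesic has dense orbit in $Q$.
\end{lemma}

\begin{proof}
The orbit closure $Y$ projects onto $T^1M$. So some translate $Yg$, $g\in H$, contains a frame with dense orbit. Then $Yg=Q$, and $Y=Q$.
\end{proof}

The bundle $N|_{S_x}$ descends to $\R P^{n-1}$ as the complement of the tautological line. Its top Stiefel--Whitney class is $\tau^{n-1}\ne0$, where $\tau$ generates the mod $2$ cohomology. Hence an even section of $N$ has a zero. Invariant sections have constant length, so \emph{every continuous invariant section of $N$ is odd}.

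The \emph{degree} of a polynomial $u$ on $S_x$ is the least degree of a polynomial on $T_xM$ that represents it. If $\deg u\le j$, let $[u]_j$ be the degree $j$ part of a representative of degree at most $j$, restricted to the cone $\{z\in T_xM\otimes\C:\ip zz=0\}$. This is well defined, it respects products, and it vanishes exactly when $\deg u<j$. The cone is irreducible, so degrees add under tensor and symmetric products.

Since the metric need not be analytic, we require two continuation lemmas. A \emph{flat point} of a section is a point where it vanishes to infinite order. A polynomial section is flat at some $v\in S_x$ if and only if its coefficients are flat at $x$.

\begin{lemma}\label{lem:doubling}
Let $u\not\equiv0$ be a smooth polynomial section with $\sup_{S_x}|u'|\le C\sup_{S_x}|u|$ for all $x$. Then $u$ has no flat point.
\end{lemma}

\begin{proof}
Fix $x$, and let $m(r)$ be the supremum of $|u|$ over the ball $B(x,r)$, for small $r$. From any $y\in B(x,2r)$ there is a cap of directions, of fixed angular radius, whose geodesics reach $B(x,r)$ within time $3r$ without leaving $B(x,2r)$. On this cap $|u|\le m(r)+3Cr\,m(2r)$. A polynomial of bounded degree is controlled by its values on such a cap. Hence $m(2r)\le C_1m(r)$ for all $r\le r_0$, with suitable constants $C_1$ and $r_0$. If $u$ is flat over $x$, iteration gives $m(r_0)=0$. So the set of such $x$ is open and closed, and therefore empty.
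\end{proof}

\begin{lemma}\label{lem:cross}
Let $u$ be a smooth homomorphism of tensor bundles over $T^1M$, of rank at most one and with no flat point. Suppose that $\ker u$ is parallel along geodesic segments on which $u\ne0$. Then along almost every geodesic the zeros of $u$ are isolated, and away from them $\ker u$ agrees with a single parallel hyperplane field.
\end{lemma}

\begin{proof}
Use flow box coordinates $(y,t)$, and consider a point where $u$ and all its $t$-derivatives vanish. Among the derivatives $\partial_t^j\partial_y^\alpha u_l$ of components that are nonzero there, take one with $|\alpha|$ minimal. Removing one $y$-derivative gives a function $G$ with $G=\partial_tG=0$ and $dG\ne0$ at the point. The point is thus critical for the projection of the hypersurface $\{G=0,\ dG\ne0\}$ to the $y$ variables. There are countably many such $G$. By Sard's theorem, along almost every geodesic all zeros of $u$ have finite order.

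At such a zero write $u=(t-t_0)^j\tilde u$ in a parallel frame, with $\tilde u(t_0)\ne0$. The hyperplanes $\ker u$ on the two sides of $t_0$ both lie in $\ker\tilde u(t_0)$, so they coincide.
\end{proof}

\section{The transitivity group and a large invariant subbundle}\label{sec:trans}

Restricting $Q$ to one sphere $S_x$ reduces the structure group of $TS^{n-1}$ to $H$. Such reductions were studied by Leonard \cite{Leonard} and \v Cadek--Crabb \cite{CC}, and were applied to frame flows by Brin and Gromov \cite{BG}. The next proof builds on their arguments. For $n\equiv2\pmod4$ the statement is essentially known: see \cite{BHJM}, and \cite{MS,ZZ} for $n=134$.

\begin{prop}\label{prop:group}
Let $n\ge6$ be even and admissible. There are an $H$-invariant subspace $U\subset\R^{n-1}$ of codimension $k<\rho(n)$ and a subgroup of $H$ which fixes $U^\perp$ pointwise and is transitive on the unit sphere of $U$.
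\end{prop}

\begin{proof}
Put $\rho=\rho(n)$. The space $\mathcal V$ of injective linear maps $\R^\rho\to\R^{n-1}$ is $(n-2-\rho)$-connected. By Adams' theorem, the clutching class of $Q|_{S_x}$ in $\pi_{n-2}(H)$ has nonzero image in $\pi_{n-2}(\mathcal V)$. This class is a sum of classes from the simple factors of the universal cover of $H$. For each factor, the induced map to $\pi_{n-2}(SO(n-1))$ is the sum of the maps given by its irreducible summands in $\R^{n-1}$. So there are a simply connected simple factor $L$ and an irreducible summand $U$ for $L$ such that
\[
\phi:L\to SO(U)\subset SO(n-1)\to\mathcal V
\]
is not null-homotopic. The last arrow is evaluation on a $\rho$-frame, and the homotopy class does not depend on the frame.

Let $r=\dim U$ and $k=n-1-r$. Then $k<\rho$, since otherwise the frame could be taken in $U^\perp$. Connectivity gives $\dim L\ge n-1-\rho>\dim SO(k)$. So $L$ acts trivially on $U^\perp$, and $U$ is $H$-invariant because the image of $L$ is normal. It remains to prove transitivity.

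Put $j=\rho-k$, and take $k$ vectors of the frame in $U^\perp$. A straight line homotopy in the other $j$ vectors shows:
\begin{itemize}
\item[$(*)$] there are no injective linear maps $\alpha,\beta:\R^j\to U$ with $\beta(x)\notin\R\cdot L\alpha(x)$ for all $x\neq0$.
\end{itemize}
Let $c$ be the codimension in $U$ of a principal orbit. For fixed $\alpha$, the maps $\beta$ with $\beta(x)\in\R\cdot L\alpha(x)$ for some $x\ne0$ form a set of codimension at least $(c-1)-(j-1)$. Hence $c\le j$. We want $c=1$, so suppose that $2\le c\le j\le\rho$.

If $\rho=2$, then $c=2$ and $r=n-1$ is odd. An irreducible representation with $c=2$ has the orbits of the isotropy representation of an irreducible symmetric space of rank two \cite{HL}. The only such space of odd dimension is $SU(3)/SO(3)$. So $n=6$ and $L=S^3$ acts through $SO(3)$. Here $\pi_3(\mathcal V)=H_3(\mathcal V)=\mathbb Z/2$, and $\phi$ factors through a double cover of oriented $3$-manifolds. It is therefore null-homotopic, a contradiction.

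If $\rho\ge4$, admissibility and $r=n-1-\rho+j$ give
\[
r\ge 3\rho^2-3\rho+2,\qquad r\ge41,\qquad \rho\le r/10 .
\]
Since $r\le\dim L+c$, we have $41\le r\le\frac{10}9\dim L$. By Weyl's dimension formula, the real irreducible representations in this range are:
\begin{enumerate}
\item[(i)] the defining representations of $SO(m)$, $SU(m)$, $Sp(m)$ on $\mathbb F^m$, where $\mathbb F=\R,\C,\mathbb H$;
\item[(ii)] representations of these groups on symmetric, skew, Hermitian or skew-Hermitian matrices, trace-free where necessary;
\item[(iii)] those with $(L,r)=(F_4,52)$, $(E_6,54)$, $(Spin(12),64)$, $(SU(8),70)$, $(E_6,78)$, $(E_7,112)$, $(Spin(16),128)$, $(E_7,133)$, $(E_8,248)$.
\end{enumerate}
In case (i), $c=1$.

In case (ii) let $l=\dim_\R\mathbb F^m$. Consider the matrices $xy^*\pm yx^*$ in $U$ with $x\perp y$, where $*$ is the appropriate transpose. They form an $L$-invariant cone of dimension at most $2l-1$. In each family $r\ge41$ implies $2l-1\le\frac9{10}r\le r-j$, so a generic $j$-plane meets the cone only at $0$. Fixing $x$ gives a linear subspace of the cone of dimension at least $l-4$. From $l(l+1)/2\ge r>2\rho^2$ we get $l\ge2\rho$, so this dimension is at least $j$. This contradicts $(*)$.

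In case (iii), if $\rho=4$ then $n\equiv4\pmod8$ and $r\equiv1,2$ or $3\pmod 8$, which does not occur in the list. If $\rho\ge8$ then $r\ge170$, so $r=248$ and $\rho\le9$. As $8\mid n$ and $r<n<r+\rho$, we get $n=256$. But $\rho(256)=17$.
\end{proof}

The conclusion also holds, with $k=1$, if $n=4$ and $H=SO(2)$. In either situation $U$ and $U^\perp$ define a smooth invariant orthogonal splitting
\[
N=E\oplus F,\qquad \operatorname{rank}F=k .
\]
The bundle $v\mapsto E(-v)$ is invariant too, so it comes from an $H$-invariant subspace of the same dimension as $U$. Since $U$ is irreducible and $2\dim U>n-1$, that subspace is $U$. Thus $E$ and $F$ are even.

\begin{lemma}\label{lem:zero}
Let $V\subset T_xM$ be a subspace with $\dim V>jk$, and let $s_1,\dots,s_j$ be continuous even maps from its unit sphere to $T_xM$. Then some unit $v\in V$ has $s_i(v)\perp F(v)$ for all $i$.
\end{lemma}

\begin{proof}
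On $\R P^{n-1}$ the top Stiefel--Whitney classes of $E$ and $F$ have product $\tau^{n-1}$, so $w_k(F)=\tau^k$. The $s_i$ project to a section of $F^{\oplus j}$ over the projective space of $V$, where $\tau^{jk}\ne0$.
\end{proof}

\begin{lemma}\label{lem:scalar}
Suppose that some distinguished field along a dense geodesic does not lie in $F$. Then there is a function $\lambda$ on $T^1M$ with $K(v,f)=\lambda(v)$ for all nonzero $f\in E(v)$. If $k=1$, then either $\lambda\equiv-a^2$, or $F(v)$ is an eigenline of $R_v$ for every $v$ and a fixed convex combination of its eigenvalue and $\lambda(v)$ equals $-a^2$.
\end{lemma}

\begin{proof}
In a parallel frame belonging to $Q$, the field is a vector $w=w_1+w_2$ with $w_1\in U^\perp$ and $0\ne w_2\in U$. By Lemma \ref{lem:dense}, $K(v,qw)=-a^2$ for every $v$ and every $q\in Q$ over $v$. By Proposition \ref{prop:group},
\[
\ip{R_v(qw_1+f)}{qw_1+f}=-a^2\qquad\text{for all $f\in E(v)$ with $|f|=|w_2|$.}
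\]
Comparing $f$ with $-f$ shows that $R_v(qw_1)\perp E(v)$ and that $\ip{R_vf}f$ does not depend on $f$. The two alternatives for $k=1$ are the cases $w_1=0$ and $w_1\ne0$.
\end{proof}

\section{Invariant subbundles and the Bianchi identity}\label{sec:bianchi}

We begin with identities valid for any smooth invariant orthogonal splitting $N=E\oplus F$. Let $\Pi(v)$ be the orthogonal projection of $T_xM$ onto $E(v)$. For $\xi\in N(v)$, let $D_\xi$ and $\nabla_\xi$ be the vertical and horizontal derivatives. For $f\in E(v)$ define $B_\xi f\in F(v)$ by
\[
(D_\xi\Pi)f=B_\xi f-\ip f\xi v .
\]
Vectors such as $\xi$ and $f$ are always extended as parallel fields along the geodesic.

Along a variation through geodesics with normal Jacobi field $J$, the derivative of $\Pi$ is $\nabla_J\Pi+D_{J'}\Pi$. Since $\Pi'=0$, we have $(\nabla_J\Pi+D_{J'}\Pi)'=[R(v,J),\Pi]$. The initial data $(0,\xi)$ and $(\xi,0)$ give
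\begin{equation}\label{eq:ode}
(\nabla_\xi\Pi)f=-B'_\xi f,\qquad B''_\xi f=-B_{R_v\xi}f+(R(\xi,v)f)^F ,
\end{equation}
where the superscript denotes projection to $F$.

\begin{lemma}\label{lem:identities}
Suppose that $K(v,f)=\lambda(x)$ for all $v\in S_x$ and $0\ne f\in E(v)$. Put $T=R-\lambda R^1$, and let $p:E\to F$ be the restriction of $T_v$. For $f,h\in E(v)$ and $\xi\in N(v)$,
\begin{equation}\label{eq:vert}
T(f,v,f,\xi)=\ip{pf}{B_\xi f},
\end{equation}
\begin{equation}\label{eq:bianchi}
\ip{p'f}{B_hf}+\ip{pf}{3B'_hf-B'_fh}-\ip{ph}{B'_ff}=d\lambda(f)\ip fh-d\lambda(h)|f|^2 .
\end{equation}
If $\lambda\equiv-1$, then $b=B_ff$ satisfies
\begin{equation}\label{eq:b}
\ip{b''-b}{\xi}=\ip{pf}{B_\xi f}-\ip{\xi}{B_{pf}f}\qquad(\xi\in F(v)).
\end{equation}
\end{lemma}

\begin{proof}
The hypothesis says that $\Pi T_v\Pi=0$. Its vertical derivative gives (\ref{eq:vert}). Its horizontal derivative gives
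\[
(\nabla_\xi T)(f,v,v,h)=\ip{ph}{B'_\xi f}+\ip{pf}{B'_\xi h}.
\]
Differentiating (\ref{eq:vert}) along the geodesic gives
\[
(\nabla_vT)(h,f,v,f)=\ip{p'f}{B_hf}+\ip{pf}{B'_hf}.
\]
Substituting these in
\[
(\nabla_hR)(f,v,v,f)+(\nabla_fR)(v,h,v,f)+(\nabla_vR)(h,f,v,f)=0
\]
yields (\ref{eq:bianchi}). Finally, (\ref{eq:b}) follows from (\ref{eq:ode}), (\ref{eq:vert}) and $R_vf=-f+pf$.
\end{proof}

From here through Proposition \ref{prop:large}, $E$ and $F$ are the bundles of Section \ref{sec:trans}, and we assume that
\begin{equation}\label{eq:standing}
K(v,f)=\lambda(v)\ \text{ for }0\ne f\in E(v),\qquad k\ge1,\qquad n>(k+1)(3k+1).
\end{equation}
In particular $n>4k+4$.

\begin{lemma}
The function $\lambda$ is constant.
\end{lemma}

\begin{proof}
Let $v_1,v_2\in S_x$. The space $E(v_1)\cap E(v_2)$ has dimension at least $n-2-2k>2k$. By Lemma \ref{lem:zero} it contains a unit vector $f$ with $v_1,v_2\perp F(f)$, that is, with $v_1,v_2\in E(f)$. Then $\lambda(v_i)=K(v_i,f)=\lambda(f)$. So $\lambda$ is a function on $M$, and Lemma \ref{lem:identities} applies.

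Suppose that $h=\operatorname{grad}\lambda$ is nonzero at $x$. Apply Lemma \ref{lem:zero} on $h^\perp$ to $s_1(v)=h$ and $s_2(v)=T_vh$. We obtain $v$ with $h\in E(v)$ and $ph=0$. Since $\dim E(v)>2k+1$, there is a unit $f\in E(v)$ orthogonal to $h$ with $pf=p'f=0$. Now (\ref{eq:bianchi}) gives $|h|^2=0$, a contradiction.
\end{proof}

Rescale so that $\lambda=-1$. If this value were extremal, $p$ would vanish automatically. To extract $p=0$ from (\ref{eq:bianchi}) we need $B$ to be far from degenerate, and this is forced by topology.

\begin{lemma}\label{lem:fat}
There is an open set $\Omega\subset T^1M$, meeting every $S_x$, with the following property. Let $v\in\Omega$, let $Z\subset E(v)$ have codimension at most $k$, and let $A:Z\to F(v)$ be a nonzero linear map. Then $\ip{Af}{B_hf}\ne0$ for some $f,h\in Z$. In particular, the vectors $B_hf$ with $f,h\in Z$ span $F(v)$.
\end{lemma}

\begin{proof}
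Put $j=3k+1$. Call a $j$-plane $W\subset E(v)$ \emph{good} if the map $N(v)\to\Hom(W,F(v))$, $\xi\mapsto B_\xi|_W$, is onto. Let $\Omega$ be the open set of $v$ for which a good plane exists. For such $v$ the good planes are Zariski open, hence dense.

Fix $x$, and map the manifold of pairs $(v,W)$, with $v\in S_x$ and $W\subset E(v)$, to the Grassmannian of $j$-planes in $T_xM$. This map is onto, by Lemma \ref{lem:zero} applied on $W^\perp$ to a basis of $W$, because $n-j>jk$. By Sard's theorem its differential is onto $\Hom(W,W^\perp)$ at some pair. The $\Hom(W,F(v))$ component of this differential is $B_\xi|_W$, where $\xi$ is the variation of $v$. So $W$ is good, and $\Omega$ meets $S_x$.

Given $v$, $Z$ and $A$, choose a good $W$ such that $A$ is nonzero on $W_0=W\cap Z$. Then $\dim W_0\ge2k+1$. Choose $u\in F(v)$ not orthogonal to $AW_0$. As $Z$ has codimension at most $2k$ in $N(v)$, the maps $B_h|_{W_0}$ with $h\in Z$ form a subspace of codimension at most $2k$ in $\Hom(W_0,F(v))$. This subspace contains a nonzero element $\ell\otimes u$ of $W_0^*\otimes u$. For the corresponding $h$, the form $\ip{Af}{B_hf}=\ip{Af}u\,\ell(f)$ is not identically zero on $W_0$. The last assertion follows by taking $A$ of rank one.
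\end{proof}

\begin{lemma}\label{lem:p}
We have $p=0$. That is, $R_vf=-f$ for all $f\in E(v)$.
\end{lemma}

\begin{proof}
Let $v\in\Omega$ and $Z=\ker p$. For $f,h\in Z$, equation (\ref{eq:bianchi}) reads $\ip{p'f}{B_hf}=0$. So $p'|_Z=0$ by Lemma \ref{lem:fat}. Polarizing (\ref{eq:bianchi}) in $f$ now gives
\[
\ip{p'f}{B_he}=-\ip{pf}{3B'_he-B'_eh}\qquad(f\in E(v),\ e,h\in Z).
\]
The vectors $B_he$ span $F(v)$. They do so uniformly as $v$ ranges over a compact subset of $\Omega$, since Lemma \ref{lem:fat} applies to the compact family of all subspaces of codimension $k$. Therefore
\begin{equation}\label{eq:bound}
|p'f|\le C|pf|\qquad(f\in E(v)),
\end{equation}
with $C$ uniform on compact subsets of $\Omega$.

Suppose that the maximal rank $i$ of $p$ on $T^1M$ is positive. Extend $p$ to the polynomial section $T_v\Pi$, and put $P=\Lambda^ip$. Then $P$ is polynomial, has rank at most one, and is not identically zero. By (\ref{eq:bound}), $p'=Ap$ for an endomorphism $A$ of norm at most $C$, so $|P'|\le iC|P|$. Some compact subset of $\Omega$ contains a cap of fixed radius in every $S_x$, and the polynomial $P'$ is controlled by its values on that cap. Lemma \ref{lem:doubling} shows that $P$ has no flat point.

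By (\ref{eq:bound}) the map $(p,p')$ has rank at most $i$ on $\Omega$. Its minors are polynomial, so this holds everywhere. Hence $\ker p\subset\ker p'$ wherever $P\ne0$. There $\ker p$ is parallel along geodesics, since a section $f$ of it has $pf'=-p'f=0$. The spaces $\ker p$ and $\ker P$ determine each other, so Lemma \ref{lem:cross} applies. It gives a dense geodesic along which $p$ kills a parallel subspace of $E$ of codimension $i\le k$.

By Lemma \ref{lem:dense} there is then a nonzero $w\in U$ with $p(qw)=0$ for all $q\in Q$. The orbit $Hw$ spans $U$, so $p=0$, a contradiction.
\end{proof}

\begin{prop}\label{prop:large}
Under the assumptions (\ref{eq:standing}), $M$ is locally symmetric.
\end{prop}

\begin{proof}
By Lemma \ref{lem:p} and (\ref{eq:b}), $b=B_ff$ is a bounded solution of $b''=b$ along each complete geodesic. So $B_ff=0$. For parallel fields $f,h$ in $E$ put $y=B_fh=-B_hf$.

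By (\ref{eq:vert}), $T(f,v)f=0$, so $T(f,v)h=-T(h,v)f$. The first Bianchi identity then gives $T(f,h)v=2T(f,v)h$. The vertical and horizontal derivatives of $T_v\Pi=0$ give
\[
T(f,h)v+T(f,v)h+T_vB_hf=0,\qquad(\nabla_\xi T)(f,v)v=T_vB'_\xi f .
\]
Thus $T(f,v)h=\frac13T_vy$ and $T(f,h)v=\frac23T_vy$. Insert these in (\ref{eq:ode}) and in
\[
(\nabla_vT)(f,h)v+(\nabla_fT)(h,v)v+(\nabla_hT)(v,f)v=0 .
\]
The result is the pair of equations
\begin{equation}\label{eq:pair}
y''=y+\tfrac13T_vy,\qquad T_v'y+4T_vy'=0 .
\end{equation}
They hold for all $y$ in the space $\mathcal Y$ of constant linear combinations of the fields $B_fh$ along a given geodesic.

When $k=1$ this system reduces to Ermakov's equation, whose classical linearization suggests differentiating $|y|^2$. We find
\begin{align*}
(|y|^2)''&=2|y'|^2+2|y|^2+\tfrac23\ip{T_vy}y,\\
(|y|^2)'''&=8\ip y{y'}+\tfrac83\ip{T_vy}{y'}+\tfrac23\ip{T'_vy}y=4(|y|^2)' .
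\end{align*}
Since $|y|^2$ is bounded on $\R$, it is constant.

Take a geodesic with initial vector in $\Omega$. Evaluation $\mathcal Y\to F$ is injective at all times, because lengths are constant. It is onto at time $0$ by Lemma \ref{lem:fat}, and hence at all times. So $y'=Ay$ for a field $A$ of skew-symmetric endomorphisms of $F$. By (\ref{eq:pair}), $A'+A^2=I+\frac13T_v$ on $F$. The skew part of this equation says that $A'=0$. The symmetric part then says that $T_v|_F$ is parallel.

As $T_v|_E=0$, we conclude that $(\nabla_vR)(\cdot,v)v=0$ for $v\in\Omega$. This expression is polynomial in $v$, so it vanishes for all $v$. By a classical polarization argument \cite[2.35]{Besse}, $\nabla R=0$.
\end{proof}

The inequality in (\ref{eq:standing}) fails for $n=4,6$. There we use two local results. An almost Hermitian manifold is \emph{nearly K\"ahler} if $(\nabla_vJ)v=0$ for all $v$. Such a manifold is K\"ahler in dimension $4$, and in dimension $6$ it is K\"ahler or Einstein with positive scalar curvature \cite{Gray}. A K\"ahler manifold with vanishing Bochner tensor and constant scalar curvature is locally symmetric (\cite{Matsumoto}; see also \cite{Bryant}).

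\begin{prop}\label{prop:small}
If $n=4$ or $6$, $k=1$, and the hypothesis of Lemma \ref{lem:scalar} holds, then $M$ is locally symmetric.
\end{prop}

\begin{proof}
Rescale so that $a=1$, and put $T=R+R^1$. It suffices to prove $\nabla R=0$ on the open set $O\subset M$ where $T\ne0$. As $H$ is connected, $F$ is spanned by an invariant unit section $e$, which is odd and polynomial. We claim that it has degree one over each point of $O$.

In the first alternative of Lemma \ref{lem:scalar}, $T_v=e\otimes\ell+\ell\otimes e$ with $\ell$ a nonzero polynomial. So $\deg e\le2$. In the second,
\[
R_v=\lambda(I-v\otimes v)+(\mu-\lambda)\,e\otimes e ,
\]
with $\mu\not\equiv\lambda$ on the fiber because $T\ne0$. From $R_ve=\mu e$ we get $\deg\mu\le2$, and taking the trace gives $\deg\lambda\le2$. So $e\otimes e$ has degree at most $4$, and again $\deg e\le2$. The claim follows by parity.

Thus $e(v)=Jv$ on $O$, with $J$ skew and orthogonal. Invariance says that $J$ is nearly K\"ahler. Since the curvature is negative, it is K\"ahler.

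In the second alternative, $Jv$ is an eigenvector of $R_v$. The derivative of the holomorphic sectional curvature in a direction $\xi\perp v$ is $4\ip{R_vJv}{J\xi}=0$. By the K\"ahler version of Schur's lemma, $O$ is locally a complex space form.

In the first alternative, subtract from $R$ the K\"ahler curvature tensor of holomorphic curvature $-4$. The difference $\tilde R$ has zero curvature on planes $v\wedge f$ with $f\perp v,Jv$. So $\tilde R(Jv,v,v,Jv)=\widetilde{\Ric}(v,v)|v|^2$. The Bochner tensor is the harmonic part of this quartic, and so vanishes. Averaging over the sphere gives $\tilde s/(m(m+1))=\tilde s/(2m)$, where $n=2m$ and $\tilde s$ is the scalar curvature of $\tilde R$. So $\tilde s=0$, and $O$ has constant scalar curvature. It is therefore locally symmetric.
\end{proof}

The first main result now follows.

\begin{thmone}
Let $M$ be a closed, negatively curved manifold of admissible dimension $n$. If every geodesic carries $\rho(n)$ linearly independent distinguished fields, then $M$ is locally symmetric.
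\end{thmone}

\begin{proof}
For odd $n$ this is \cite{Con}, and for $n=2$ the hypothesis is empty. Let $n\ge6$ be even. Since $k<\rho(n)$, some distinguished field along a dense geodesic does not lie in $F$. This is all that we use. If $k=0$, Lemma \ref{lem:dense} shows that $K\equiv-a^2$. If $k=1$ and $n=6$, apply Proposition \ref{prop:small}. In all other cases
\[
n>\rho(n)(3\rho(n)-2)\ge(k+1)(3k+1),
\]
so Lemma \ref{lem:scalar} and Proposition \ref{prop:large} apply.
\end{proof}

\begin{proof}[Proof of Corollary 1]
Suppose that $M$ is not locally symmetric. By the proof just given, $k=1$ and a distinguished field along a dense geodesic spans $F$. So the invariant unit section $e$ of $F$ has $K(v,e(v))\equiv-a^2$.

Put $T=R+a^2R^1$. The vector field $T_ve$ on $S_x$ is orthogonal to $e$. As $\rho(n)=2$, it vanishes at some $v$. Equation (\ref{eq:vert}), applied to the invariant bundle $\R e$, shows that $T(e,v)e=0$ there as well. These two conditions say that $v\wedge e$ is a critical point of the sectional curvature, with value $-a^2$. This is contrary to the hypothesis.

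So $M$ is locally symmetric, and in these dimensions it is real or complex hyperbolic. In the real case $-a^2$ would again be a critical value.
\end{proof}

\section{Dimension four}\label{sec:four}

The case not yet covered is that of a distinguished field fixed by $H$. We treat it by examining leading terms of polynomial sections. The study of such leading terms, under pinching assumptions, is also the basis of \cite{CLMS,ZZ}.

\begin{lemma}\label{lem:hopf}
A polynomial unit vector field $f$ on $S^3$ whose orbits are great circles has degree one.
\end{lemma}

\begin{proof}
Its flow is $\varphi_\theta(v)=\cos\theta\,v+\sin\theta\,f(v)$. The Jacobian $j_\theta$ is a polynomial, and so is its reciprocal $j_{-\theta}\circ\varphi_\theta$. Degrees add, so $j_\theta$ is constant and the flow preserves volume. By a theorem of Gluck and Gu \cite{GG}, a volume-preserving great circle flow on $S^3$ is a Hopf flow, which is linear.
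\end{proof}

\begin{lemma}\label{lem:algebra}
Let $e_1,e_2,e_3$ be an orthonormal frame of odd polynomial vector fields on $S^3$, with $\deg e_1\ge3$. Let $T$ be an algebraic curvature tensor on $\R^4$ such that $T_ve_1=\kappa(v)e_3$ for some function $\kappa$. Then $T=0$.
\end{lemma}

\begin{proof}
Let $X\cong\C P^1\times\C P^1$ be the projective null quadric. We use the following observation twice. A rational map from $X$ to the null conic of a Euclidean $3$-space which commutes with complex conjugation is not constant, because the conic has no real point.

Let $d$ be the largest degree of the $e_i$, and put $s_i=[e_i]_d$. From $\sum e_i\otimes e_i=I-v\otimes v$ we get $\sum s_i\otimes s_i=0$. So the rows of the matrix $(s_1,s_2,s_3)$ span a totally isotropic subspace of $\C^3$, which generically is a line. The $s_i$ are therefore proportional, with ratios given by a rational map $[\mu_1:\mu_2:\mu_3]$ from $X$ to the null conic. By the observation it is not constant, so no $\mu_i$ vanishes identically. In particular $\deg e_1=d$.

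Write $f=e_1$, $s=s_1$ and $\omega=v\wedge f$. We have $\ip ss=\ip sz=0$. Also $z\wedge s\not\equiv0$. Otherwise the even polynomial $\omega$ would have degree at most $d-1$, whereas $-\omega^2=f\otimes f+v\otimes v$ has degree $2d$. So $z\wedge s$ is generically a totally isotropic plane, and it belongs to one of the two rulings of $X$. Choose the orientation so that it lies in $\Lambda^-$. Then the self-dual part $\omega^+$ has degree at most $d-1$.

Decompose $T$ into trace-free Weyl parts $W^\pm$ and the Kulkarni--Nomizu product of the metric with a symmetric form $S$. With suitable normalizations, $\ip{T_vf}f=0$ reads
\begin{equation}\label{eq:four}
S(v,v)+S(f,f)+W^+(\omega^+,\omega^+)+W^-(\omega^-,\omega^-)=0 .
\end{equation}
In degree $2d+2$ this gives $W^-(z\wedge s,z\wedge s)=0$. These planes are dense in their ruling, so $W^-$ vanishes on the null cone of $\Lambda^-$, and $W^-=0$. In degree $2d$ we then get $S(s,s)=0$.

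The function $\kappa$ is a polynomial of degree at most $2$. In degree $d+2$ the equation $T_vf=\kappa e_3$ reads $S(z,z)s-S(s,z)z=[\kappa]_2\,s_3$. Hence
\begin{equation}\label{eq:ratio}
S(s,z)=0,\qquad S(z,z)\,\mu_1=[\kappa]_2\,\mu_3 .
\end{equation}

Suppose that $S(z,z)\not\equiv0$ on $X$. Its divisor has bidegree $(2,2)$ and meets a generic line of the ruling in the double point $[s]$. So it equals $2C$ plus lines of that ruling, where $C$ is irreducible and meets each such line once. The curve $C$ is invariant under conjugation. It is not a line, since an invariant line has real points. Thus $C$ has bidegree $(1,1)$, and the divisor is exactly $2C$.

Put $\psi=(\mu_1+i\mu_2)/\mu_3$. By (\ref{eq:ratio}),
\[
\psi-1/\psi=2\mu_1/\mu_3=2[\kappa]_2/S(z,z).
\]
So the divisor of $\psi$ is supported on the single irreducible curve $C$, and $\psi$ is constant. Then $[\mu_1:\mu_2:\mu_3]$ is constant, a contradiction.

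Hence $S$ is a multiple of the metric, and $W^+(\omega^+,\omega^+)$ is constant by (\ref{eq:four}). The polynomial $\omega^+$ has constant length. It is not constant, because $f$ is twice its contraction with $v$. Its leading term defines a rational map from $X$ to the null conic of $\Lambda^+$, on whose image $W^+$ vanishes. By the observation the image is dense, so $W^+=0$. Now (\ref{eq:four}) gives $S=0$.
\end{proof}

\begin{thmtwo}
A closed, negatively curved $4$-manifold with a distinguished field along every geodesic is real or complex hyperbolic.
\end{thmtwo}

\begin{proof}
It suffices to prove local symmetry. Rescale so that $a=1$. By Lemma \ref{lem:dense} there is a unit $w\in\R^3$ with $K(v,qw)=-1$ for all $q\in Q$. The group $H$ is $SO(3)$, $SO(2)$ or trivial. If $H=SO(3)$, the curvature is constant. If $H=SO(2)$ does not fix $w$, Proposition \ref{prop:small} applies.

We may therefore assume that $H$ fixes $w$. Then $f=qw$ is an invariant unit section of $N$ with $K(v,f)\equiv-1$. It is odd and polynomial. Let $d$ be its largest degree on a fiber. If $d=1$, then $f(v)=Jv$ for a nearly K\"ahler, hence K\"ahler, structure of constant holomorphic curvature, and we are done. Suppose that $d\ge3$.

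Apply Lemma \ref{lem:identities} with $E=\R f$, so that $F$ has rank two and $T=R+R^1$. The section $b=B_ff$ is the acceleration of the orbits of $f$ on the spheres $S_x$. Taking $\xi=f$ in (\ref{eq:vert}) gives $b\perp pf$. Taking $\xi=pf$ in (\ref{eq:b}) then gives $b''\perp pf$. Where $pf=0$, the same equation gives $b''=b$. So $b\wedge b''=0$ everywhere.

The function $\det(v,f,b,b')$ is therefore invariant, and hence constant. It is odd, because $v,f,b$ are odd and $b'$ is even. We conclude that
\[
b\wedge b'=0 .
\]

Next we show that $b$ has no flat point. The top spherical harmonic component $f_d$ solves the first order linear system $[f_d']_{d+1}=0$ on $M$. Its symbol at a nonzero complex covector $\zeta$ is multiplication by $\zeta(z)$ on the null cone, which is injective. Such a system has finite type, so a solution is determined by a finite jet at any one point \cite{Spencer}. Thus $f_d$ has no flat point. The unit vector fields of degree at most $d$ on $S^3$ form a compact real algebraic set, on which $b\equiv0$ implies $f_d=0$ by Lemma \ref{lem:hopf}. The {\L}ojasiewicz inequality gives constants $C$ and $l$ with $\|f_d\|_{L^2(S_x)}^l\le C\|b\|_{L^2(S_x)}$ for all $x$. So $b$ has no flat point either.

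Apply Lemma \ref{lem:cross} to the covector $\ip b\cdot$. Along some dense geodesic, $b$ is orthogonal to a parallel unit field in $F$. By Lemma \ref{lem:dense} there is a unit $w_3\perp w$ with $b\perp qw_3$ for all $q\in Q$. Since $b\not\equiv0$, this rules out $H=SO(2)$.

So $H$ is trivial, and there is an invariant orthonormal frame $e_1=f,e_2,e_3$ of $N$ with $b$ a multiple of $e_2$. As $b\ne0$ on a dense set and $T_vf=pf\perp b$, the vector $T_vf$ is everywhere a multiple of $e_3$. Lemma \ref{lem:algebra} shows that $T=0$ on the dense set where $f_d\ne0$. Hence $M$ has constant curvature.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

The proofs in even dimension use only one distinguished field along one dense geodesic. In Theorem 1 the number $\rho(n)$ serves only to find such a field outside $F$. We have therefore proved a dichotomy under Constantine's original hypothesis, in every even admissible dimension $n\ge6$ and with no pinching. Either $M$ is locally symmetric, or all distinguished fields along dense geodesics lie in a smooth invariant subbundle of rank less than $\rho(n)$.

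The second situation does occur, for the minimal curvature of complex hyperbolic space. We expect that it occurs only for locally symmetric metrics. We have proved the corresponding statement in dimension four, but the identity $b\wedge b''=0$ used there depends on $\{v,f\}^\perp$ being a plane. In even dimensions $n\ge6$ we leave the question open. Any counterexample has non-ergodic frame flow, so by \cite{ZZ} it is not strictly $1/4$-pinched. If its holonomy were $SO(n)$, it would also disprove a conjecture of Brin \cite[Conjecture 2.9]{Brin82}.

The $35$ omitted dimensions come from the dimension counts in Sections \ref{sec:trans} and \ref{sec:bianchi}, above all that of Lemma \ref{lem:fat}. We see no reason for Theorem 1 to fail in them.

\end{document}
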